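\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ls}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Nonlinear Schr\"odinger equations on surfaces with coefficients of critical smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation on a closed surface, for an operator $-\rho^{-1}\dv A\nabla$ whose coefficients have only the critical smoothness $B^{2/r}_{r,\infty}$, up to logarithms. We prove global well-posedness in the energy space, with unconditional uniqueness, for all powers and for subcritical exponential growth. This covers $H^1$ metrics, cusp-free surfaces of bounded integral curvature, and the Neumann problem in Weil--Petersson quasidiscs. The proof rests on a Trudinger inequality in time, which replaces the logarithm of Brezis and Gallou\"et by a double logarithm. In the class considered the double logarithm is optimal, and Strichartz estimates can fail to gain anything over the Sobolev embedding.
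\end{abstract}

\section{Introduction}

In two space dimensions the defocusing Schr\"odinger equation
\begin{equation}\label{int0}
i\partial_tu+\Delta u=|u|^{p-1}u
\end{equation}
is energy subcritical for every $p>1$. Weak solutions of finite energy exist under very mild assumptions on the geometry. Their uniqueness and regularity are harder to obtain, because $H^1$ just fails to embed into $L_\infty$.

Two methods are in use. The first relies on a substitute for the missing embedding, either Trudinger's inequality \cite{Tru} or the inequality
\begin{equation}\label{int1}
\|v\|_{\infty}\ls\sqrt{\log N}\qquad\text{if}\quad \|v\|_{H^1}\le1,\quad\|\Delta v\|_{2}\le N,\quad N\ge3,
\end{equation}
of Brezis and Gallou\"et. It needs hardly any smoothness, but it is limited to $p\le3$, cf.\ \cite{BG,Vl,OO}. Ozawa and Visciglia \cite{OV} extended it to $p=4$ for data in $H^2$. The second method relies on Strichartz estimates
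\begin{equation}\label{int2}
\|e^{it\Delta}v\|_{L_q([0,1],L_\infty)}\ls\|v\|_{H^s}\qquad\text{with some } s<1 .
\end{equation}
It reaches all powers, but it needs smoothness. Such estimates were proved by Burq, G\'erard and Tzvetkov \cite{BGT} for smooth closed surfaces, by Anton \cite{An} and Blair, Smith and Sogge \cite{BSS} for Lipschitz metrics and smooth boundaries, and by Blair, Ford, Herr and Marzuola \cite{BFHM} for polygons and flat surfaces with finitely many cone points. Rough coefficients of a special structure are treated in \cite{FS}. H\"older coefficients can still be regularised with an error of power size, and we claim no novelty for them.

This leaves the problem whether \eqref{int0} is well-posed for large $p$ when the regularity of the coefficients is only scale invariant. Such coefficients may be discontinuous, and the density of the area may vanish or blow up on a dense set. To our knowledge the problem has been open even for $H^1$ metrics and for surfaces whose curvature is a general signed measure. We solve it for all coefficients with the critical smoothness $B^{2/r}_{r,\infty}$, $r<\infty$, and we allow an additional logarithmic loss.

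In Section 3 we show that for solutions of the Schr\"odinger equation the factor $\sqrt{\log N}$ in \eqref{int1} improves, on average in time, to $\sqrt{\log\log N}$, cf.\ Theorem~\ref{thm-exp} and Corollary~\ref{cor-BG}. Where the coefficients are almost constant we freeze them and use dispersion for a short time, an idea familiar from \cite{BGT,An}. At the remaining places we use no dispersion at all. At a fixed point of the surface the Littlewood--Paley pieces of a solution oscillate in time at lacunary frequencies, so their sum has Gaussian tails by the theorem of Chang, Wilson and Wolff \cite{CWW}. Critical smoothness makes these places so few that a union bound suffices.

Section 4 contains the well-posedness result, Theorem~\ref{thm-NLS}, and its consequences for singular surfaces and Neumann problems. In the short last section we construct coefficients of critical smoothness for which \eqref{int2} fails for every $s<1$ and the double logarithm is attained. Thus the second method cannot give Theorem~\ref{thm-NLS}. Definitions, examples and stationary estimates are gathered in Section~2. The case of merely bounded measurable coefficients remains open.

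\section{Coefficients of critical smoothness}

We write $a\ls b$ if $a\le Cb$, and $a\sim b$ if $a\ls b\ls a$. In Sections 2 and 3 the constants $C,c>0$ depend only on the coefficients, the atlas and the exponent $r$ below. Squares have sides parallel to the axes. For a square $Q$ we denote by $\ell(Q)$ its side length, by $aQ$ its concentric dilate, and by $\av{b}_Q$ the Lebesgue mean of $b$ over $Q$.

Put $Q_0=[0,1)^2$ and $Q_*=(-4,5)^2$. Let $M$ be a closed connected smooth surface. We fix finitely many charts, each defined on a neighbourhood of $\overline{Q_*}$, such that the images of $Q_0$ cover $M$.

\begin{definition}\label{def-medium}
(i) A \emph{medium} on $M$ consists of a Hermitian form $\cE(u,v)$ on $H^1(M)$ and a measure $\mu$, obtained by integrating the local expressions $A\nabla u\cdot\nabla\bar v\dd x$ and $\rho\dd x$. We require constants $K\ge1$ and $\sigma>1$ such that in each chart $A$ is measurable, real and symmetric, $K^{-1}\le A\le K$, $\log\rho\in L_1(Q_*)$, and
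\begin{equation}\label{Ainf}
\av{\rho^\sigma}_Q^{1/\sigma}\le K\exp\av{\log\rho}_Q\qquad\text{for all squares }Q\subset Q_* .
\end{equation}

(ii) The medium has \emph{critical smoothness} if there is $r\in[1,\infty)$ such that, after increasing $K$,
\begin{equation}\label{crit}
\int_{Q_*\cap(Q_*-z)}|b(x+z)-b(x)|^r\dd x\le K|z|^2\log^K\big(e+|z|^{-1}\big),\qquad z\ne0,
\end{equation}
in each chart, for $b=A$ and for $b=\log\rho$.
\end{definition}

\begin{remark}
Condition \eqref{Ainf} is a form of Muckenhoupt's $A_\infty$ condition. It is trivial if $\rho\sim1$. Without the logarithm, \eqref{crit} says that $b\in B^{2/r}_{r,\infty}$ when $r>2$. A Riemannian metric $g$ corresponds to $\rho=\sqrt{\det g}$ and $A=\rho g^{-1}$.
\end{remark}

\begin{proposition}\label{prop-ex}
Suppose that in each chart $A\in H^1(Q_*)$ is real, symmetric, bounded and uniformly elliptic, and
\begin{equation}\label{logpot}
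\log\rho(x)=\frac1\pi\int\log\frac1{|x-y|}\dd\omega(y)+\psi(x).
\end{equation}
Here $\psi\in H^1(Q_*)$, and $\omega$ is a finite signed measure of compact support with $\omega(\{x\})<2\pi$ for all $x$. Then $A$ and $\rho$ define a medium of critical smoothness.
\end{proposition}

\begin{proof}
\emph{Step 1.} We verify \eqref{crit} with $r=3$. For $H^1$ functions we extend to $\R^2$ and apply $\|g\|_3^3\ls\|g\|_2^2\|\nabla g\|_2$ to $g=b(\cdot+z)-b$. For the potential we use Minkowski's inequality and the identity $\int_{\R^2}|\log|x+z|-\log|x||^3\dd x=C|z|^2$.

\emph{Step 2.} For \eqref{Ainf} we use the argument of Brezis and Merle \cite{BM}. By compactness there is $0<m<2\pi$ with $\omega^+(3Q)\le m$ for all sufficiently small $Q\subset Q_*$. Denote the first term in \eqref{logpot} by $P$. For $x\in Q$, the kernel minus its mean over $Q$ is bounded if $y\notin3Q$. If $y\in3Q$, it differs by a bounded amount from $\log(3\ell(Q)/|x-y|)\ge0$. Hence
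\[
P(x)-\av{P}_Q\le C+\frac1\pi\int_{3Q}\log\frac{3\ell(Q)}{|x-y|}\dd\omega^+(y).
\]
By Jensen's inequality, $\av{e^{s(P-\av{P}_Q)}}_Q\le C_s$ for $1<s<2\pi/m$. By Trudinger's inequality the same holds for $\psi$ and all $s$. H\"older's inequality gives \eqref{Ainf} for small squares. In particular $\rho\in L_\sigma(Q_*)$, which settles the remaining squares.
\end{proof}

From now on we fix a medium and $r\in[1,\infty)$. In the case of critical smoothness, $r$ is the exponent in \eqref{crit}. For a dyadic square $Q\subset Q_0$ and $n\ge0$ let
\[
\beta(Q)=\av{\,|A-\av{A}_{3Q}|+|\log\rho-\av{\log\rho}_{3Q}|\,}_{3Q},\qquad
\cR(n)=n+1+\sum_{\mu(Q)\ge2^{-n}}\beta(Q)^r .
\]
The sum runs over the dyadic subsquares of $Q_0$ in all charts. For $\lambda\ge1$ let $\cC(\lambda)$ be the family of maximal dyadic squares $Q\subset Q_0$ with $\mu(Q)\le1/\lambda$, in a given chart. We call them \emph{cells}.

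\begin{lemma}\label{lem-cells}
\begin{itemize}
\item[{\upshape\bfseries (i)}] If $Q'\subset Q\subset Q_*$ are squares with $\ell(Q)\le7\ell(Q')$, then $\mu(Q)\ls\mu(Q')$.
\item[{\upshape\bfseries (ii)}] $\cC(\lambda)$ is a finite partition of $Q_0$. Its cells satisfy $\mu(Q)\sim1/\lambda$, and the squares $3Q$ have bounded overlap.
\item[{\upshape\bfseries (iii)}] In the case of critical smoothness, $\cR(n)\ls(n+1)^{K+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b=\log\rho$. By \eqref{Ainf} and Jensen's inequality, $\mu(Q)\sim|Q|e^{\av{b}_Q}$. Moreover $\av{|b-\av{b}_Q|}_Q=2\av{(b-\av{b}_Q)_+}_Q\le2K$, so $|\av{b}_Q-\av{b}_{Q'}|\le98K$. This proves (i).

H\"older's inequality gives $\mu(Q)\ls|Q|^{1-1/\sigma}$, so $\cC(\lambda)$ is a finite partition. Maximality and (i) give $\mu(Q)\sim1/\lambda$. Given $x$, let $Q$ be a largest cell with $x\in3Q$. All cells with this property lie in $7Q$, and $\mu(7Q)\ls1/\lambda$. This proves (ii).

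For (iii) let $b$ be $A$ or $\log\rho$. Bounding the mean oscillation by a double mean and using \eqref{crit}, we get
\[
\sum_{\ell(Q)=2^{-j}}\av{|b-\av{b}_{3Q}|}_{3Q}^r\ls2^{4j}\int_{|z|\le5\cdot2^{-j}}|z|^2\log^K\big(e+|z|^{-1}\big)\dd z\ls(j+1)^K .
\]
Finally, $\mu(Q)\ge2^{-n}$ forces $j\ls n+1$.
\end{proof}

\subsubsection*{The spectral decomposition}

For functions on $M$ we write $\|\cdot\|_q$ for the norm of $L_q(\mu)$. Since $\rho\in L_\sigma$, the space $H^1(M)$ embeds compactly into $L_q(\mu)$ for $q<\infty$. By Poincar\'e's inequality, $\cE(v,v)+\|v\|_2^2$ is equivalent to the square of its norm. Let $L=-\rho^{-1}\dv A\nabla$ be the self-adjoint operator in $L_2(\mu)$ defined by $\cE$. Put
\[
H=1+L,\qquad \|v\|_{\cH^s}=\|H^{s/2}v\|_2,\qquad P_k=\mathbf 1_{[2^k,2^{k+1})}(H),\qquad S_n=\sum_{k=0}^nP_k .
\]
Thus $\cH^1=H^1(M)$, $\cH^2$ is the domain of $L$, and each $P_k$ has finite rank. The inequalities of Trudinger \cite{Tru} and H\"older give
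\begin{equation}\label{trud}
\int_Me^{c|v|^2}\dd\mu\le C\qquad\text{if }\|v\|_{\cH^1}\le1 .
\end{equation}

\begin{lemma}\label{lem-ell}
There is $\alpha\in(0,1)$ such that for $v\in\cH^2$, every square $Q$ with $2Q\subset Q_*$, and $x,y\in Q$,
\begin{equation}\label{hoelder}
|v(x)-v(y)|\ls\Big(\frac{|x-y|}{\ell(Q)}\Big)^\alpha\big(\|v\|_{\cH^1}+\mu(Q)^{1/2}\|Lv\|_2\big).
\end{equation}
Moreover,
\begin{gather}
\|P_kv\|_\infty\ls2^{k/2}\|P_kv\|_2,\label{bern}\\
\|S_nv\|_\infty\ls\sqrt{n+1}\,\|v\|_{\cH^1},\qquad\|v-S_nv\|_\infty\ls2^{-n/2}\|Hv\|_2 .\label{BG}
\end{gather}
\end{lemma}

\begin{proof}
We have $-\dv A\nabla v=\rho Lv$. For $s=2\sigma/(\sigma+1)>1$, H\"older's inequality, \eqref{Ainf} and Lemma~\ref{lem-cells}(i) give
\[
\ell(Q)^{2-2/s}\|\rho Lv\|_{L_s(2Q,\mathrm dx)}\ls\mu(Q)^{1/2}\|Lv\|_2 .
\]
In the plane, the De Giorgi--Nash theorem \cite[Thm.~8.24]{GT} bounds an interior H\"older norm of a solution by its $L_2$ norm and the $L_s$ norm of the right-hand side. We apply it, after scaling, to $v-\av{v}_{2Q}$. Poincar\'e's inequality then gives \eqref{hoelder}.

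On a cell $Q\in\cC(2^k)$ we have $\inf_Q|P_kv|\le\mu(Q)^{-1/2}\|P_kv\|_2$. Together with \eqref{hoelder} this proves \eqref{bern}. Summation over $k$ yields \eqref{BG}.
\end{proof}

\section{Exponential integrability in time}

Let $I=[0,1]$, and let $X$ be the space of all $u$ for which
\[
\|u\|_X=\|u\|_{L_\infty(I,\cH^1)}+\|i\partial_tu-Hu\|_{L_\infty(I,L_2(\mu))}
\]
is finite. We always take the representative which is continuous in $L_2(\mu)$.

In the next two lemmas $\|u\|_X\le1$. We write $u_k=P_ku$, $F_k=i\partial_tu_k-Hu_k$ and $c_k(t)=2^{k/2}\|u_k(t)\|_2$. Each $u_k$ is Lipschitz in time, with values in a finite-dimensional space of continuous functions. By \eqref{bern} and the self-adjointness of $H$,
\begin{equation}\label{ck}
\begin{gathered}
\|u_k(t)\|_\infty\ls c_k(t),\qquad \|F_k(t)\|_\infty\ls2^{k/2},\\
\sum_kc_k(t)^2\le1,\qquad|c_k(t)-c_k(s)|\le2^{k/2}|t-s| .
\end{gathered}
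\end{equation}
The first lemma concerns a single point of the surface.

\begin{lemma}\label{lem-point}
For all $x\in M$, $m\ge0$ and $\Lambda>0$,
\[
|\{t\in I:|S_mu(t,x)|>\Lambda\}|\le Ce^{-c\Lambda^2}.
\]
\end{lemma}

\begin{proof}
Let $\mathbb E_j$ be the averaging operator over the dyadic intervals of length $2^{-j}$, and let $\mathbb D_j=\mathbb E_j-\mathbb E_{j-1}$. By \cite[Thm.~3.1]{CWW}, a real function $g$ with $\sum_{j\ge1}|\mathbb D_jg|^2\le B^2$ almost everywhere on $I$ satisfies
\begin{equation}\label{cww}
|\{t\in I:g(t)-\mathbb E_0g>\Lambda\}|\le e^{-\Lambda^2/(2B^2)} .
\end{equation}
Put $g_k=u_k(\cdot,x)$. Fix $t$ and $j\ge1$, and let $J$ be the dyadic interval of length $2^{1-j}$ containing $t$. By \eqref{ck}, $c_k\le c_k(t)+2^{k/2+1-j}$ on $\overline J$.

If $k\le j$, the equation for $u_k$ and \eqref{bern} give $|g_k'|\ls2^kc_k(t)+2^{k/2}$ on $J$. Hence
\[
|\mathbb D_jg_k(t)|\ls2^{k-j}c_k(t)+2^{k/2-j}.
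\]
If $k>j$, we integrate the identity $u_k=i\partial_tH^{-1}u_k-H^{-1}F_k$ over $J$ and over its halves. By \eqref{bern} this gives
\[
|\mathbb D_jg_k(t)|\ls2^{j-k}c_k(t)+2^{-k/2}.
\]
The same identity gives $|\mathbb E_0g_k|\ls2^{-k/2}$. So $g=g_0+\dots+g_m$ satisfies
\[
|\mathbb E_0g|\ls1,\qquad|\mathbb D_jg(t)|\ls\sum_k2^{-|j-k|}c_k(t)+2^{-j/2}.
\]
Young's inequality and \eqref{ck} yield $\sum_j|\mathbb D_jg(t)|^2\ls1$. Now we apply \eqref{cww} to $\pm\operatorname{Re}g$ and $\pm\operatorname{Im}g$.
\end{proof}

The second lemma concerns the part of the surface where the coefficients are almost constant. Let $R\ge R_0$, where $R_0$ is a sufficiently large constant. With $\gamma=\frac12(1-\frac1\sigma)$ we put
\begin{equation}\label{param}
\delta=R^{-1/\alpha},\qquad T=R^6\delta^{-2},\qquad D=(RT\delta^{-3})^2,\qquad\ve=D^{-3/(2\gamma)} .
\end{equation}
All these numbers are fixed powers of $R$. For $2^k\ge D^3$ we call a cell $Q\in\cC(2^k/D)$ \emph{flat} if $\beta(Q)\le\ve$. The union of the flat cells in a given chart is denoted by $G_k$.

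\begin{lemma}\label{lem-flat}
If $2^k\ge D^3$, then
\[
\big|\big\{t\in I:\ \sup_{G_k}|u_k(t)|>CR^{-1}\big\}\big|\le CR^{-2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\lambda=2^k$ and let $Q$ be a flat cell. We rescale so that the wavelength on $Q$ becomes $1$. Put
\[
\bar A=\av{A}_{3Q},\qquad\bar\rho=\exp\av{\log\rho}_{3Q},\qquad h=(\lambda\bar\rho)^{-1/2},\qquad\tilde Q=\{y:hy\in Q\},
\]
\[
w(\tau,y)=u_k(\tau/\lambda,hy),\qquad\tilde A(y)=A(hy),\qquad\tilde\rho(y)=\rho(hy)/\bar\rho .
\]
Norms in the variable $y$ refer to Lebesgue measure. We have $|\tilde Q|=\lambda\bar\rho|Q|\sim\lambda\mu(Q)\sim D$. On $3\tilde Q$,
\[
i\tilde\rho\,\partial_\tau w+\dv\tilde A\nabla w=\tilde\rho\,\tilde F,\qquad\tilde F(\tau,y)=\lambda^{-1}(F_k+u_k)(\tau/\lambda,hy).
\]
By \eqref{bern} and \eqref{ck}, uniformly in $\tau$,
\begin{equation}\label{wbounds}
|w|+|\partial_\tau w|\ls1,\qquad\|\nabla w\|_{L_2(3\tilde Q)}\ls1,\qquad|\tilde F|\ls\lambda^{-1/2}\le D^{-3/2}.
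\end{equation}

The set where $|\log\tilde\rho|>\sqrt\ve$ occupies at most the fraction $\sqrt\ve$ of $3\tilde Q$. Outside this set $|\tilde\rho-1|\le2\sqrt\ve$. On the set we use H\"older's inequality and \eqref{Ainf}, and obtain $\av{|\tilde\rho-1|}_{3\tilde Q}\ls\ve^\gamma=D^{-3/2}$. As $A$ is bounded, also $\av{|\tilde A-\bar A|^2}_{3\tilde Q}\ls\ve\le D^{-3}$. Therefore
\begin{equation}\label{close}
\|\tilde\rho-1\|_{L_1(3\tilde Q)}+\|\tilde A-\bar A\|_{L_2(3\tilde Q)}\ls D^{-1/2}.
\end{equation}
In particular every square of side $h$ centred in $Q$ has $\mu$-measure $\ls1/\lambda$.

Let $\phi\ge0$ be a smooth function with integral $1$, supported in the unit disc, and let $\phi_\delta=\delta^{-2}\phi(\cdot/\delta)$. Since $\|Lu_k\|_2\ls\lambda^{1/2}$, estimate \eqref{hoelder} on those squares gives
\begin{equation}\label{moll}
|w-\phi_\delta*w|\ls\delta^\alpha=R^{-1}\qquad\text{on }\tilde Q .
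\end{equation}

\emph{Step 2.} We compare $w$ with a free solution. Let $\bar\Delta=\dv\bar A\nabla$ and $U(\tau)=e^{i\tau\bar\Delta}$ on $\R^2$. Choose a smooth function $0\le\chi\le1$ which equals $1$ on $2\tilde Q$, is supported in the interior of $3\tilde Q$, and satisfies $|\nabla^j\chi|\ls D^{-j/2}$ for $j=1,2$. Then
\[
(i\partial_\tau+\bar\Delta)(\chi w)=e_1+\dv e_2+e_3,
\]
where
\begin{align*}
e_1&=i\chi(1-\tilde\rho)\partial_\tau w+\chi\tilde\rho\tilde F-\nabla\chi\cdot(\bar A-\tilde A)\nabla w,\\
e_2&=\chi(\bar A-\tilde A)\nabla w,\qquad e_3=2\bar A\nabla\chi\cdot\nabla w+w\bar\Delta\chi .
\end{align*}
By \eqref{wbounds} and \eqref{close}, $\|e_1\|_{L_1}+\|e_2\|_{L_1}+\|e_3\|_{L_2}\ls D^{-1/2}$.

Let $[\tau_0,\tau_1]\subset[0,\lambda]$ have length at most $T$. We write
\[
\chi w(\tau_0)=g_Q+e_0,\qquad g_Q=\chi\tilde\rho^{1/2}w(\tau_0).
\]
As $|1-\tilde\rho^{1/2}|\le|1-\tilde\rho|$, we have $\|e_0\|_{L_1}\ls D^{-1/2}$. By Fourier inversion, uniformly in $\tau$, the operator $e\mapsto U(\tau)(\phi_\delta*e)$ has norm $\ls\delta^{-2}$ from $L_1$ to $L_\infty$ and norm $\ls\delta^{-1}$ from $L_2$ to $L_\infty$. Composed with $\dv$, it has norm $\ls\delta^{-3}$ from $L_1$ to $L_\infty$.

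We apply Duhamel's formula to $\phi_\delta*(\chi w)$, which equals $\phi_\delta*w$ on $\tilde Q$. The terms $e_0,\dots,e_3$ contribute at most $CT\delta^{-3}D^{-1/2}=CR^{-1}$. With \eqref{moll} we obtain, for $\tau\in[\tau_0,\tau_1]$,
\begin{equation}\label{compare}
\sup_{\tilde Q}|w(\tau)|\le Y_Q(\tau)+CR^{-1},\qquad Y_Q(\tau)=\|\phi_\delta*U(\tau-\tau_0)g_Q\|_{L_\infty(\R^2)} .
\end{equation}

\emph{Step 3.} We sum over the flat cells; the time variable $\tau$ is the same for all of them. Strichartz's inequality \cite{Str} states that $\|U(\cdot)g\|_{L_4(\R^3)}\ls\|g\|_{L_2(\R^2)}$. A linear change of variables shows that it is uniform in $\bar A$. Since $\|\phi_\delta*g\|_{L_\infty}\ls\delta^{-1/2}\|g\|_{L_4}$, we get $\int Y_Q^4\dd\tau\ls\delta^{-2}\|g_Q\|_{L_2}^4$. By Lemma~\ref{lem-cells}(ii),
\[
\sum_Q\|g_Q\|_{L_2}^2\le\lambda\sum_Q\int_{3Q}|u_k(\tau_0/\lambda)|^2\dd\mu\ls1 .
\]
Thus $\int\max_QY_Q^4\dd\tau\ls\delta^{-2}$. So the set of $\tau\in[\tau_0,\tau_1]$ with $\max_QY_Q(\tau)>R^{-1}$ has measure $\ls R^4\delta^{-2}=TR^{-2}$. We cover $[0,\lambda]$ by at most $2\lambda/T$ such intervals and return to $t=\tau/\lambda$. The claim follows from \eqref{compare}.
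\end{proof}

\begin{theorem}\label{thm-exp}
For every medium and every $r\in[1,\infty)$ there are $c,C>0$ such that
\begin{equation}\label{main}
\int_0^1\exp\big(c\,\|S_nu(t)\|_\infty^2\big)\dd t\le C\,\cR(n)
\end{equation}
for all $n\ge0$ and all $u$ with $\|u\|_X\le1$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $R\ge R_0\cR(n)$, so that $R\ge n+1$. We use the parameters \eqref{param} and work in one chart. Let $k_0$ be the least integer with $2^{k_0}\ge D^3$. Then $k_0\ls\log R$.

Let $k_0\le k\le n$. The cells of $\cC(2^k/D)$ have measure at least $cD2^{-k}\ge2^{-n}$, so at most $\ve^{-r}\cR(n)$ of them are not flat. Each of these is a union of at most $CD$ cells of $\cC(2^k)$. Let $Z_k$ be the set of centres of these smaller cells. Then
\[
\sum_{k=k_0}^n\#Z_k\ls(n+1)D\ve^{-r}\cR(n)\le R^{C_1}.
\]
We apply Lemma~\ref{lem-point} at each point of each $Z_k$, with $\Lambda$ a large multiple of $\sqrt{\log R}$. We also apply Lemma~\ref{lem-flat} for each $k$. This gives a set $E\subset I$ with $|E|\ls R^{-1}$ such that for $t\notin E$ and $k_0\le k\le n$,
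\begin{equation}\label{offE}
\max_{z\in Z_k}|S_ku(t,z)|\ls\sqrt{\log R},\qquad\sup_{G_k}|u_k(t)|\ls R^{-1}.
\end{equation}

\emph{Step 2.} Let $t\notin E$ and $x\in Q_0$. Let $m$ be the largest $k\in[k_0,n]$ with $x\notin G_k$. If there is none, put $m=\min(n,k_0-1)$. In both cases \eqref{offE} gives
\[
|S_nu(t,x)-S_mu(t,x)|\le\sum_{m<k\le n}|u_k(t,x)|\ls nR^{-1}\le1 .
\]
In the second case $|S_mu(t,x)|\ls\sqrt{k_0}$ by \eqref{BG}. In the first case $x$ lies in a cell of $\cC(2^m)$ with centre $z\in Z_m$. Since $\|LS_mu(t)\|_2\ls2^{m/2}$, estimate \eqref{hoelder} gives $|S_mu(t,x)-S_mu(t,z)|\ls1$, and \eqref{offE} bounds $S_mu(t,z)$. So $|S_nu(t,x)|\ls\sqrt{\log R}$ in both cases.

Collecting the charts, we have proved that
\[
\big|\big\{t\in I:\|S_nu(t)\|_\infty>C_2\sqrt{\log R}\,\big\}\big|\ls R^{-1}\qquad\text{for all }R\ge R_0\cR(n).
\]
Integration of this bound gives \eqref{main} with $c=1/(2C_2^2)$.
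\end{proof}

\begin{corollary}\label{cor-BG}
Let $1\le q<\infty$ and $\|u\|_X\le1$. Then
\begin{equation}\label{moments}
\|S_nu\|_{L_q(I,L_\infty)}\ls\sqrt{q+\log\cR(n)} .
\end{equation}
If the medium has critical smoothness and $\|u\|_{L_\infty(I,\cH^2)}\le N$ with $N\ge3$, then
\begin{equation}\label{loglog}
\|u\|_{L_q(I,L_\infty)}\ls\sqrt{q+\log\log N} .
\end{equation}
\end{corollary}

\begin{proof}
Let $s=q+\log\cR(n)$. Since $y^s\le(Cs)^{s/2}e^{cy^2}$ for $y\ge0$, Theorem~\ref{thm-exp} gives $\|S_nu\|_{L_s(I,L_\infty)}\ls\sqrt s\,\cR(n)^{1/s}\ls\sqrt s$. This proves \eqref{moments}. For \eqref{loglog} we take $2^{n/2}\sim N$ and use \eqref{BG} and Lemma~\ref{lem-cells}(iii).
\end{proof}

\begin{remark}
For an arbitrary medium $\beta(Q)\ls1$ and $\log\cR(n)\ls n+1$. Then \eqref{moments} gives no more than the Brezis--Gallou\"et bound \eqref{BG}. Any subexponential growth of $\cR$ gives an improvement. The forcing term is only required to be bounded in $L_2(\mu)$, so the theorem applies directly to weak solutions of nonlinear equations.
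\end{remark}

\section{Well-posedness in the energy space}

Let $V\in C^1([0,\infty))$ be real with $V(0)=0$, and let $f(z)=V'(|z|^2)z$. We assume that there is a nondecreasing function $\Phi\ge1$ with
\begin{equation}\label{growth}
|f(z)-f(z')|\le\Phi\big(\max(|z|,|z'|)\big)|z-z'|,\qquad\lim_{s\to\infty}\frac{\log\Phi(s)}{s^2}=0 .
\end{equation}
Examples are $|z|^{p-1}z$ with $p>1$ and $(e^{|z|^a}-1)z$ with $0<a<2$. We consider the equation and the energy
\begin{equation}\label{NLS}
i\partial_tu=Lu+f(u),\qquad E(u)=\cE(u,u)+\int_MV(|u|^2)\dd\mu .
\end{equation}
By \eqref{trud}, $\Phi(|v|)$ is bounded in every $L_q(\mu)$, $q<\infty$, when $v$ ranges over a bounded subset of $\cH^1$. On such a set the maps $v\mapsto f(v)\in L_2(\mu)$ and $v\mapsto\int V(|v|^2)\dd\mu$ are therefore bounded and continuous with respect to $\|\cdot\|_2$. A \emph{weak solution} on a compact interval $J$ is a function $u\in L_\infty(J,\cH^1)$ which satisfies \eqref{NLS} in $\cH^{-1}$.

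\subsection{Media of critical smoothness}

\begin{theorem}\label{thm-NLS}
Let the medium have critical smoothness, and let $f$ satisfy \eqref{growth}.
\begin{itemize}
\item[{\upshape\bfseries (i)}] Let $B>0$ and $0<\vartheta<1$. There is a constant $C$ such that any two weak solutions on an interval $J$ of length at most $1$, both bounded by $B$ in $\cH^1$, satisfy
\[
\|u(t)-v(t)\|_2\le C\|u(s)-v(s)\|_2^{\vartheta},\qquad s,t\in J .
\]
In particular, weak solutions are determined by their initial values.
\item[{\upshape\bfseries (ii)}] Let $V\ge0$. For every $u_0\in\cH^1$ there is a solution $u\in C(\R,\cH^1)$ with $u(0)=u_0$. It conserves $\|u\|_2$ and $E(u)$. The map $u_0\mapsto u$ is continuous from $\cH^1$ to $C(J,\cH^1)$ for every compact interval $J$.
\item[{\upshape\bfseries (iii)}] If in addition $u_0\in\cH^2$, then $u\in C(\R,\cH^2)\cap C^1(\R,L_2(\mu))$. For every $0<\eta<1$ there is a constant $C$, depending also on $u_0$, with
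\[
\|u(t)\|_{\cH^2}\le\exp\big(C(1+|t|)^{1/(1-\eta)}\big).
\]
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1.} Fix $0<\eta<1$. By \eqref{growth}, $\Phi(s+2)\le C_ae^{as^2}$ for every $a>0$. We take $a$ small and combine Theorem~\ref{thm-exp}, Lemma~\ref{lem-cells}(iii) and Jensen's inequality. This gives
\begin{equation}\label{key}
\int_0^1\Phi\big(\|S_nu(t)\|_\infty+2\big)\dd t\le C(n+1)^\eta,\qquad n\ge0,
\end{equation}
uniformly for $u$ in a bounded subset of $X$. The remaining steps insert \eqref{key} into the schemes of Yudovich and Vladimirov \cite{Yu,Vl} and of Brezis and Gallou\"et \cite{BG}.

\emph{Step 2.} We prove (i). After a translation $J\subset I$. We continue $u$ and $v$ to $I$ by the group $e^{-itH}$. They then lie in a bounded subset of $X$ determined by $B$. Let $w=u-v$ and $y=\|w\|_2^2$. On $J$,
\[
|y'|=2\Big|\operatorname{Im}\int\big(f(u)-f(v)\big)\bar w\dd\mu\Big|\le2\int\big(\Phi(|u|)+\Phi(|v|)\big)|w|^2\dd\mu .
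\]
The set where $|u-S_nu|>1$ has $\mu$-measure at most $2^{-n}B^2$, and $\Phi(|u|)|w|^2$ is bounded in $L_2(\mu)$. The same holds for $v$. Hence
\[
|y'|\le2\big(\Phi(\|S_nu\|_\infty+1)+\Phi(\|S_nv\|_\infty+1)\big)y+C2^{-n/2}.
\]
Gronwall's lemma and \eqref{key} give
\[
y(t)\le\big(y(s)+C2^{-n/2}\big)\exp\big(C(n+1)^\eta\big)\qquad\text{for all }n\ge0 .
\]
If $y(s)=0$, we let $n\to\infty$. Otherwise we take the least $n\ge0$ with $2^{-n/2}\le y(s)$. Since $\eta<1$, this proves (i).

\emph{Step 3.} We prove (ii). The finite-dimensional system
\[
i\partial_tu^m=Lu^m+S_mf(u^m),\qquad u^m(0)=S_mu_0,
\]
conserves $\|u^m\|_2$ and $E(u^m)$, and $E(S_mu_0)\to E(u_0)$. As $V\ge0$, the functions $u^m$ exist for all times and are bounded in $\cH^1$, and $\partial_tu^m$ is bounded in $\cH^{-1}$. A subsequence converges in $L_2(\mu)$, locally uniformly in time. Its limit $u$ is a weak solution with $\|u(t)\|_2=\|u_0\|_2$ and $E(u(t))\le E(u_0)$. By (i), the same construction started from $u(t)$ at time $t$ produces $u$ again. Thus $E(u_0)\le E(u(t))$, and the energy is conserved.

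Now let $v_{0,l}\to u_0$ in $\cH^1$ and $t_l\to t$, and let $v_l$ be the corresponding solutions. By (i), $v_l(t_l)\to u(t)$ in $L_2(\mu)$, and hence weakly in $\cH^1$. The conservation laws and the continuity of the potential energy show that the $\cH^1$ norms converge. So the convergence is strong. The map $(t,u_0)\mapsto u(t)$ is therefore continuous, which completes (ii).

\emph{Step 4.} We prove (iii), for $t\ge0$ without loss of generality. On all unit intervals the functions $u^m$ are uniformly bounded in $X$. Put $y=\|\partial_tu^m\|_2+C_1$, with $C_1\ge e$ so large that $\|Hu^m\|_2\le y$. Differentiating the system in time, we get
\[
y'\le\Phi(\|u^m\|_\infty+1)\,y\quad\text{a.e.},\qquad\text{and}\qquad\|u^m\|_\infty\le\|S_nu^m\|_\infty+C_22^{-n/2}y
\]
by \eqref{BG}. Given $t_0$, let $n=\lceil n_0+4\log_2y(t_0)\rceil$ with a large constant $n_0$. For $t\in[t_0,t_0+1]$, as long as $C_2y\le2^{n/2}$, estimate \eqref{key} gives
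\[
\log y(t)\le\log y(t_0)+C(n+1)^\eta\le\tfrac n4\log2+C(n+1)^\eta .
\]
For large $n_0$ this implies $C_2y(t)<2^{n/2}$. By continuity the bound holds on the whole interval, that is,
\[
\log y(t)\le\log y(t_0)+C(\log y(t_0))^\eta,\qquad t_0\le t\le t_0+1 .
\]
So $(\log y)^{1-\eta}$ grows at most linearly. Since $y(0)\le\|Hu_0\|_2+C$, the bound is uniform in $m$ and passes to the limit.

In particular, on compact time intervals $u$ is bounded, and $u$ and $f(u)$ are Lipschitz with values in $L_2(\mu)$. For data in $\cH^2$ and such a forcing term, the solution of the linear equation belongs to $C(\R,\cH^2)\cap C^1(\R,L_2(\mu))$, cf.\ \cite[Sect.~4.1]{CH}.
\end{proof}

\begin{remark}
(i) Steps 2--4 use \eqref{key} for just one $\eta<1$. Suppose only that $\log\cR(n)\ls(n+1)^\kappa$ with $0<\kappa<1$, and let $f(z)=|z|^{p-1}z$. By \eqref{moments}, the theorem then holds for $1<p<1+2/\kappa$, with $\eta=\kappa(p-1)/2$ in (iii). As $\kappa\to1$ the endpoint of this range tends to the cubic power of \cite{BG,Vl}.

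(ii) For Lipschitz metrics the Strichartz estimates of \cite{An} also give Lipschitz dependence on the data in $H^1$. We do not claim this here.
\end{remark}

\subsection{Singular surfaces and Neumann problems}

Let $M$ be a closed oriented surface of bounded integral curvature in the sense of Alexandrov, with curvature measure $\omega$. It has no cusps if $\omega(\{x\})<2\pi$ for all $x$. By the theorems of Reshetnyak and Huber, cf.\ \cite{Re,Tro}, $M$ then carries a conformal structure in whose charts the metric is $\rho|\mathrm dx|^2$, with $\log\rho$ of the form \eqref{logpot} and $\psi$ harmonic. Its Laplacian is the operator $L$ with $A$ the identity. Proposition~\ref{prop-ex} therefore gives the following.

\begin{corollary}
Theorem~\ref{thm-NLS} holds for the Laplacian of
\begin{itemize}
\item[{\upshape\bfseries (i)}] every Riemannian metric on $M$ which is uniformly comparable to a smooth one and has coefficients in $H^1$;
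\item[{\upshape\bfseries (ii)}] every closed oriented surface of bounded integral curvature without cusps, with no restriction on the sign or the size of its curvature.
\end{itemize}
\end{corollary}

Boundaries are handled by reflection, as in \cite{An,BFHM}. Let $\mathbb U$ be the unit disc.

\begin{corollary}\label{cor-Neu}
Let $\Psi$ be a conformal map of $\mathbb U$ onto $\Omega\subset\mathbb C$, and suppose that
\begin{equation}\label{SC}
\log|\Psi'(z)|=\int_{\partial\mathbb U}\log\frac1{|z-\zeta|}\dd\nu(\zeta)+\psi_0(z).
\end{equation}
Here $\psi_0\in H^1(\mathbb U)$, and $\nu$ is a finite signed measure with $\nu(\{\zeta\})<1$ for all $\zeta$. Then Theorem~\ref{thm-NLS} holds for the Neumann Laplacian in $\Omega$, with $\cH^1=H^1(\Omega)$.
\end{corollary}

\begin{proof}
We extend the metric $|\Psi'|^2|\mathrm dz|^2$ to a metric $\rho|\mathrm dz|^2$ on the Riemann sphere which is invariant under $z\mapsto1/\bar z$, and we extend $\psi_0$ evenly. Since $|1/\bar z-\zeta|=|z-\zeta|/|z|$ for $|\zeta|=1$, we have on $\mathbb C$
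\[
\tfrac12\log\rho(z)=\int\log\frac1{|z-\zeta|}\dd\nu(\zeta)+\big(\nu(\partial\mathbb U)-2\big)\log_+|z|+\psi_0(z).
\]
This has the form \eqref{logpot} with $\omega=2\pi\nu$, and the point at infinity is covered by symmetry. So we have a medium of critical smoothness.

Composition with $\Psi$ followed by even reflection maps $H^1(\Omega)$ onto the even functions in $\cH^1$. It doubles the mass and the energy. It preserves weak solutions, because odd test functions contribute nothing. By uniqueness, solutions with even data remain even.
\end{proof}

\begin{remark}
For constant $\psi_0$, formula \eqref{SC} is Paatero's representation \cite{Pa} for domains of bounded boundary rotation. These may have a dense set of corners, reentrant ones included, and the condition on the atoms only excludes interior angles equal to zero. The case $\nu=0$ contains all bounded Weil--Petersson quasidiscs \cite{TT}, which need not be Lipschitz domains.
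\end{remark}

\section{Optimality of the double logarithm}

The following example is built from a potential of von Neumann--Wigner type \cite{vNW}. Rescaled resonators were used by Castro and Zuazua \cite{CZ} to concentrate waves in rough media. Here they are arranged along a binary tree.

\begin{proposition}
On $\R^2/\mathbb Z^2$ there is a medium of critical smoothness, with $A$ the identity and $\frac12\le\rho\le\frac32$, which has the following properties.
\begin{itemize}
\item[{\upshape\bfseries (i)}] The estimate $\|e^{-itL}v\|_{L_1(I,L_\infty)}\ls\|v\|_{\cH^s}$ fails for every $s<1$.
\item[{\upshape\bfseries (ii)}] There are arbitrarily large $N$ and functions $u$ with $\|u\|_X\le1$, $\|u\|_{L_\infty(I,\cH^2)}\le N$ and $\|u\|_{L_1(I,L_\infty)}\ge c\sqrt{\log\log N}$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1.} We construct one resonator. Let $J_0$ be the Bessel function. Let $0\le\zeta\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $s=|x|$ and $0<a\le1$ put
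\[
g(s)=1+a\int_0^s\zeta(\tau)\tau J_0(\tau)^2\dd\tau,\qquad\varphi=J_0\,g^{-8},\qquad b=-8g'/g .
\]
A direct calculation gives
\[
\Delta\varphi+(1+W)\varphi=0\quad\text{on }\R^2,\qquad W=-\big(2bJ_0'/J_0+b'+b^2+b/s\big).
\]
The function $W$ is smooth, since $b$ contains the factor $\zeta J_0^2$. The function $J_0$ and its derivatives are $O(s^{-1/2})$, so $|W|+|\nabla W|\le Ca/g$ with $C$ independent of $a$. We fix $a$ so small that $|W|\le\frac12$. As $g\sim1+s$,
\[
|W|+|\nabla W|\ls(1+s)^{-1},\qquad|\varphi|+|\nabla\varphi|\ls(1+s)^{-8}.
\]
On the unit disc, $W=0$ and $\varphi=J_0\ge\frac12$.

\emph{Step 2.} Let $h_j=2^{-10^j}$ and $\lambda_j=h_j^{-2}$ for $j\ge1$. For a word $\nu\in\{-1,1\}^j$ put
\[
x_\nu=\Big(3\sum_{l\le j}\nu_l\sqrt{h_l},\,0\Big),\qquad B_\nu=B\big(x_\nu,2\sqrt{h_j}\big).
\]
The discs of the two children of $\nu$ are disjoint and lie in $B(x_\nu,5h_j^5)\subset B(x_\nu,h_j)$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Define
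\[
W_\nu=\chi\Big(\frac{x-x_\nu}{\sqrt{h_j}}\Big)W\Big(\frac{x-x_\nu}{h_j}\Big),\qquad
\varphi_\nu=\chi\Big(\frac{2(x-x_\nu)}{\sqrt{h_j}}\Big)\varphi\Big(\frac{x-x_\nu}{h_j}\Big),
\]
and $\rho=1+\sum_\nu W_\nu$. Since $W_\nu$ vanishes on $B(x_\nu,h_j)$, at most one term is nonzero at any point. So $\frac12\le\rho\le\frac32$.

We have $\|W_\nu\|_3\ls h_j^{2/3}$ and $\|\nabla W_\nu\|_3\ls h_j^{-1/3}$. If $j_*$ is the first index with $h_{j_*}\le|z|$, then
\begin{align*}
\|\rho(\cdot+z)-\rho\|_3&\ls\sum_j2^j\min\big(h_j^{2/3},|z|h_j^{-1/3}\big)\\
&\ls2^{j_*}|z|^{2/3}\ls|z|^{2/3}\log\big(e+|z|^{-1}\big).
\end{align*}
Thus \eqref{crit} holds with $r=3$.

On the support of $\varphi_\nu$ we have $\rho=1+W((x-x_\nu)/h_j)$, except on $B(x_\nu,5h_j^5)$. This disc and the derivatives of the cut-off each contribute $O(h_j^3)$ to the $L_2$ norm of $\Delta\varphi_\nu+\lambda_j\rho\varphi_\nu$. Hence
\begin{equation}\label{quasi}
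\|(L-\lambda_j)\varphi_\nu\|_2\ls h_j^3,\qquad\|\varphi_\nu\|_{\cH^s}\ls h_j^{1-s}\quad(0\le s\le2).
\end{equation}
It follows that $\|e^{-itL}\varphi_\nu-e^{-it\lambda_j}\varphi_\nu\|_2\ls h_j^3$ for $t\in I$. As $\varphi_\nu\ge\frac12$ on $B(x_\nu,h_j)$, we get $\|e^{-itL}\varphi_\nu\|_\infty\ge\frac14$ on $I$ for large $j$. With \eqref{quasi} this proves (i).

\emph{Step 3.} For $m\ge1$ put $u=m^{-1/2}(v_1+\dots+v_m)$, where
\[
v_j=\sum_{\nu\in\{-1,1\}^j}\theta_\nu(t)\,\nu_j\,e^{-i\lambda_jt}\varphi_\nu,\qquad
\theta_\nu(t)=\prod_{l<j}\min\big(1,10^l(\nu_l\cos\lambda_lt)_+\big).
\]
At each time at most two terms of $v_j$ are nonzero. So $\|v_j\|_2\ls h_j$ and $\|Hv_j\|_2\ls h_j^{-1}$. This gives
\[
\|u(t)\|_{\cH^1}^2\ls\frac1m\sum_{j\le j'\le m}\frac{h_{j'}}{h_j}\ls1,\qquad\|u(t)\|_{\cH^2}\ls h_m^{-1}.
\]
Moreover $|\theta_\nu'|\le\sum_{l<j}10^l\lambda_l\ls h_j^{-3/10}$. By \eqref{quasi}, $\|i\partial_tu-Hu\|_2\ls\sum_j2^jh_j^{7/10}\ls1$. Thus $\|u\|_X\ls1$.

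The set $E$ of all $t\in I$ with $|\cos\lambda_lt|<10^{-l}$ for some $l$ has measure at most $2\sum_l10^{-l}<\frac14$. For $t\notin E$ let $\nu=(\operatorname{sgn}\cos\lambda_lt)_{l\le m}$. Only the initial segments of $\nu$ contribute to $u(t,x_\nu)$, and their factors $\theta$ equal $1$. Therefore
\[
\|u(t)\|_\infty\ge\operatorname{Re}u(t,x_\nu)\ge\frac1{2\sqrt m}\sum_{j\le m}|\cos\lambda_jt| .
\]
Since $\int_I|\cos\lambda_jt|\dd t\ge\frac12$, we obtain $\|u\|_{L_1(I,L_\infty)}\ge\sqrt m/8$. We take $N=h_m^{-1}$, so that $\log\log N\sim m$, and divide $u$ by a constant. This proves (ii).
\end{proof}

\end{document}
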